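\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Tr}{Tr}

\title{A Friedman theorem for cubulated hyperbolic groups}
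\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a torsion-free hyperbolic group acting geometrically on a CAT(0) cube complex. We construct finite permutation representations of $\Gamma$ in which, after the constants are removed, the norm of every element of the group algebra with nonnegative coefficients converges to its norm on the set of hyperplanes.

As a consequence, a closed Riemannian manifold with fundamental group $\Gamma$ has finite covers whose new spectrum is asymptotically bounded below by the spectrum of its hyperplane covers. For a hyperbolic $d$-manifold cubulated by geodesic hypersurfaces, $d\ge3$, this gives the generalized Selberg bound $d-2$, with no congruence or arithmeticity hypothesis. Random groups with any fixed number of relators have nearly Ramanujan Schreier graphs.

The proof is probabilistic and uses no asymptotic expansion of expected traces. We show that an outlying eigenvector could depend only weakly on the underlying random variables, and that no eigenvector with so weak a dependence is an outlier.
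\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $\Gamma$ is a non-elementary torsion-free hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $\CC$, in such a way that every hyperplane has infinite orbit. Such actions exist for free groups, surface groups, torsion-free $C'(1/6)$ groups, and uniform lattices of real hyperbolic space in every dimension. Let $\HH$ be the set of hyperplanes of $\CC$ and let
\[
\lambda_\HH:\Gamma\to\mathcal U(\ell^2(\HH))
\]
be the associated representation. For a finite $\Gamma$-set $X$, let $\pi^0_X$ be the representation on the functions on $X$ of mean zero. For $\alpha=\sum\alpha_\gamma\gamma\in\C[\Gamma]$ put $\alpha^+=\sum|\alpha_\gamma|\gamma$.

\begin{thm}\label{thm:main}
There are finite transitive $\Gamma$-sets $X_n$ with $|X_n|\to\infty$ such that for all $\alpha\in\C[\Gamma]$
\[
\limsup_{n\to\infty}\|\pi^0_{X_n}(\alpha)\|\le\|\lambda_\HH(\alpha^+)\|.
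\]
If $\alpha$ has nonnegative coefficients, then $\|\pi^0_{X_n}(\alpha)\|\to\|\lambda_\HH(\alpha)\|$.
\end{thm}

For a free group acting on its Cayley tree, $\lambda_\HH$ is a multiple of the regular representation, and the bound is the one in Friedman's theorem \cite{Fri}. For a surface group the hyperplane stabilizers can be taken cyclic, and the bound is the one that Magee, Puder and van Handel \cite{MPvH} proved for uniformly random actions. In these two cases Theorem \ref{thm:main} amounts, by the rapid decay property, to strong convergence to the regular representation; compare \cite[\S6]{MdlS}. In general it identifies the limit for groups of arbitrarily large dimension, which need not be residually free.

\medskip
\emph{Riemannian covers.} If $M'\to M$ is a finite Riemannian cover, let $\lambda_1^{\rm new}(M')$ be the least eigenvalue of the Laplacian on functions that sum to zero over each fiber. We write $\lambda_0$ for the bottom of the $L^2$ spectrum of a complete manifold.

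\begin{thm}\label{thm:riem}
Let $M$ be any closed Riemannian manifold with fundamental group $\Gamma$. The connected covers $M_n$ defined by the sets $X_n$ satisfy
\[
\liminf_{n\to\infty}\lambda_1^{\rm new}(M_n)\ge\min_H\lambda_0(H\backslash\widetilde M),
\]
where $H$ runs over the hyperplane stabilizers.
\end{thm}

So the covers have asymptotically optimal relative spectral gap whenever the hyperplanes are thin enough that $\lambda_0(H\backslash\widetilde M)=\lambda_0(\widetilde M)$. In constant curvature the right-hand side is explicit.

\begin{cor}\label{cor:hyp}
Let $M$ be a closed hyperbolic manifold of dimension $d\ge3$ which is arithmetic of simplest type, or which covers a compact reflection orbifold. Then $M$ has connected covers $M_n$ of degree tending to infinity with
\[
\lambda_1^{\rm new}(M_n)\ge d-2-o(1).
\]
\end{cor}

The number $d-2$ is the analog of Selberg's $\frac14$ for congruence hyperbolic $d$-manifolds \cite{BLS}. Here $M$ need not be congruence, and in the reflection case it need not be arithmetic. When $d=3$ the bound is the bottom of the spectrum of $\mathbb H^3$.

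\medskip
\emph{Random groups.} The theorem also shows that generic relations are compatible with optimal expansion, even when there are more relations than generators.

\begin{cor}\label{cor:random}
Fix $a\ge2$, $b\ge1$ and $\eps>0$. Let $\Gamma$ have $a$ generators and $b$ independent uniformly random cyclically reduced relators of length $\ell$. With probability tending to one as $\ell\to\infty$, the group $\Gamma$ has arbitrarily large connected finite Schreier graphs whose nontrivial eigenvalues have absolute value at most $2\sqrt{2a-1}+\eps$.
\end{cor}

\emph{What is not proved.} For $d\ge4$ the bound $d-2$ falls short of $\lambda_0(\mathbb H^d)=(d-1)^2/4$, and we do not decide whether that value can be approached. By the second part of Theorem \ref{thm:main}, our representations do not converge strongly to the regular representation if some hyperplane stabilizer is non-amenable. Our sets $X_n$ are typical for a specific random model, and we make no claim about the uniform measure on $\mathrm{Hom}(\Gamma,S_n)$.

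\subsection{New ingredient I: Spectral control of Dehn fillings}

Our construction needs finite quotients of $\CC$ whose hyperplanes are tiny compared with the whole complex. They come from an infinite quotient of $\Gamma$ in which the hyperplane stabilizers become finite. Such quotients are central to Agol's work \cite{Ago}. In \S\ref{sec:fill} we prove that they can be chosen so that the spectral radius of a given random walk is at most $\eps$ above its value on $\ell^2(\HH)$.

\subsection{New ingredient II: A random action with independent entries}

Take such a finite quotient of $\CC$ and a large finite field $\K$. A particle moving in the quotient carries a vector $\zeta\in\K^D$. On crossing the hyperplane $w$, the vector changes by
\[
\zeta\longmapsto\zeta+f(w,b_w\zeta)\,a_w,
\]
where $f$ is a uniformly random function. The vectors $a_w$ and linear forms $b_w$ are chosen so that these maps commute for crossing hyperplanes. The relations of the group therefore hold for \emph{every} $f$, and the values of $f$ can be resampled one at a time. We let $\Gamma$ act on configurations with one particle over each point of the finite quotient, so that the quotient itself contributes no eigenvalues.

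The maps above are nonlinear versions of the reflections in the Tits representation. The choice of $a_w,b_w$ is a simple instance of an orthogonal representation of a graph in general position \cite{LSS}, and the passage to configurations is the classical operation of coinduction.

\subsection{New ingredient III: The influence method}

Suppose that there is an outlying eigenvalue with probability bounded away from zero. We first prove that its eigenvectors have almost no mass near any one entry of $f$. Perturbation theory then shows that a smoothed projection onto the outliers has small total influence, in the sense of the analysis of functions on product spaces \cite{OD}. It therefore correlates with a function of $f$ of low degree. A long group element reads too many fresh entries of $f$ to have an appreciable matrix coefficient between functions of low degree, and this gives a contradiction. The last step is in the spirit of Zhandry's method for recording queries to a random oracle \cite{Zha}.

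\subsection{Prior results}

\subsubsection*{Strong convergence}

Bordenave and Collins \cite{BC} proved strong convergence for random permutation representations of free groups. Louder and Magee \cite{LM} deduced that strongly convergent permutation representations exist for limit groups. The paper \cite{MPvH}, which is our starting point, treats the uniform model for surface groups by extending the polynomial method of \cite{CGTvH}. That method requires an asymptotic expansion of expected traces.

For unitary representations, strong convergence was established for right-angled Artin groups by Magee and Thomas \cite{MT}, and with finite image for virtually special groups by Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP}. These results give flat bundles with optimal spectral gap but do not give covers. The survey \cite{Mag} discusses the difference between the two problems.

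\subsubsection*{Hyperbolic manifolds}

Near optimal spectral gaps for hyperbolic surfaces were first obtained by Hide and Magee \cite{HM}. Hide, Petri, Roig-Sanchis and Thomas \cite{HPRT} studied the spectral gap of random hyperbolic $3$-manifolds related to the Apollonian group. For congruence manifolds of dimension $d\ge4$, the bound $d-2$ predicted by Burger, Li and Sarnak \cite{BLS} was derived by Bergeron and Clozel \cite{BCl} from Arthur's classification. That argument says nothing about a non-congruence base manifold.

\subsection{Paper organization}

Elementary inequalities for spectral radii are collected in \S\ref{sec:radii}. Dehn fillings are treated in \S\ref{sec:fill}, and the random action is defined in \S\ref{sec:model}. We prove delocalization in \S\ref{sec:deloc} and the norm bound in \S\ref{sec:infl}. The results stated above are deduced in \S\ref{sec:proofs}.

\subsection{Notation}

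All $\Gamma$-sets are right $\Gamma$-sets, and $\pi_Y(\gamma)\psi(y)=\psi(y\gamma)$ on $\ell^2(Y)$. Paths and distances in cube complexes are taken in the $1$-skeleton. We fix a vertex $o\in\CC$, put $|\gamma|=\dist(o,\gamma o)$, and fix a geodesic from $o$ to $\gamma o$ for each $\gamma$. Quotients of $\Gamma$ carry the quotient length. We write $1_A$ both for an indicator function and for multiplication by it.

We use the following known facts. The hyperplane stabilizers are quasiconvex and lie in finitely many conjugacy classes. The group $\Gamma$ is virtually special \cite{Ago}. A virtually special hyperbolic group is linear over $\mathbf Z$, and its quasiconvex subgroups are separable \cite{HW}.

In \S\S\ref{sec:radii}--\ref{sec:infl} we fix $\eps\in(0,1)$ and $\alpha\in\C[\Gamma]$ with $\sum|\alpha_\gamma|=1$, and put
\[
\mu=(\alpha^+)^*\alpha^+,\qquad \rho=\|\lambda_\HH(\mu)\|=\|\lambda_\HH(\alpha^+)\|^2 .
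\]
Thus $\mu$ is a symmetric probability measure that dominates $\alpha^*\alpha$ coefficientwise. We choose an integer $s\ge2$ so that $\mu$ is supported in $S=\{\gamma:|\gamma|\le s\}$. All the choices made below can be made for finitely many $\alpha$ at once. We always include among these the uniform measure on a symmetric generating set containing $1$. For it $\rho<1$ by \cite{Kap}, and we assume $\eps$ is so small that $\rho+11\eps<1$.

\section{Spectral radii of subsets}\label{sec:radii}

For a subset $A$ of a $\Gamma$-set $Y$ define
\[
r(A)=\|1_A\pi_Y(\mu)1_A\|,\qquad A^{(n)}=AS^n .
\]
A map $\phi$ from $A$ to a $\Gamma$-set is \emph{locally equivariant} if $\phi(y\gamma)=\phi(y)\gamma$ whenever $\gamma\in S$ and $y,y\gamma\in A$. Part (b) of the next lemma is a form of the usual IMS localization formula.

\begin{lem}\label{lem:radii}
Let $A\subseteq Y$.
\begin{enumerate}
\item[(a)] If $\phi$ is locally equivariant on $A$, then $r(A)\le r(\phi(A))$.
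\item[(b)] Let $I$ be a $\Gamma$-set. Suppose that $\nu:A\to\Prob(I)$ satisfies $\|\nu_{y\gamma}-\nu_y\gamma\|_1\le\eta$ whenever $\gamma\in S$ and $y,y\gamma\in A$. Then
\[
r(A)\le r\big(\{(y,i)\in A\times I:\nu_y(i)>0\}\big)+\eta .
\]
\item[(c)] For $B\subseteq Y$ we have $r(A)\le\max\{r(B^{(n)}),r(A\setminus B)\}+2/n$.
\item[(d)] Let $\phi:Y'\to Y$ be equivariant, let $A\subseteq\phi(A')$, and suppose that $\phi$ is at most $b$-to-one on $A'^{(n)}$. Then
\[
r(A)^n\le\|\pi_Y(\mu)^n1_A\|\le\sqrt b\;r(A'^{(n)})^n .
\]
\item[(e)] If from every point of $A$ the $\mu$-random walk stays in $A$ for $n$ steps with probability at most $\theta^n$, then $r(A)\le\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
The number $r(A)$ is the supremum of $\langle\pi_Y(\mu)\psi,\psi\rangle$ over nonnegative unit vectors $\psi$ supported in $A$. For (a), use the test function $y'\mapsto(\sum_{\phi(y)=y'}\psi(y)^2)^{1/2}$ and Cauchy--Schwarz. For (b), use $\psi(y)\sqrt{\nu_y(i)}$ and the inequality $\sum_i\sqrt{\nu(i)\nu'(i)}\ge1-\|\nu-\nu'\|_1$. For (c), apply (b) to $\nu=(\chi,1-\chi)$ on two fixed points, where $\chi$ decreases linearly from $1$ to $0$ over the first $n$ steps away from $B$.

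For (d), lift $\psi$ to $A'$ along a section of $\phi$. Summation over fibers commutes with $\mu$ and has norm at most $\sqrt b$ on $\ell^2(A'^{(n)})$. This gives the second inequality, and the first follows from positivity. Part (e) is the Schur test for $(1_A\pi_Y(\mu)1_A)^n$.
\end{proof}

If $G$ is a quotient of $\Gamma$ and $\Lambda\le G$, then $r(\Lambda\backslash G)=\lim_n\mu^n(\Lambda)^{1/n}$. This number increases with $\Lambda$. It is unchanged by conjugation and by passing to a subgroup of finite index, and it equals $r(G)$ if $\Lambda$ is amenable. In particular $r(\Gamma)\le\rho$. We also have $\mu^n(g)\le r(G)^n$ for every $g\in G$.

\section{Spectral control of Dehn fillings}\label{sec:fill}

For a quotient $G$ of $\Gamma$, let $G^\times$ denote $G\setminus\{1\}$ with the conjugation action. The aim of this section is the following.

\begin{prop}\label{prop:fill}
Let $\Gamma_1\lhd\Gamma$ have finite index. There is $N\lhd\Gamma$ contained in $\Gamma_1$ such that $G=\Gamma/N$ is hyperbolic and virtually special, every hyperplane stabilizer has finite image in $G$, and
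\[
r(G)\le\rho+\eps,\qquad r(G^\times)\le\rho+\eps .
\]
\end{prop}

We need two results from the literature. Recall that the cusped space of a relatively hyperbolic group is the proper hyperbolic graph obtained from a Cayley graph by attaching a combinatorial horoball to each peripheral coset. A quasiconvex subgroup of a hyperbolic group has finite \emph{height}, which is zero exactly when the subgroup is finite.

\begin{thm}[Agol, Groves, Manning, Wise]\label{thm:filling}
Let $G$ be hyperbolic and virtually special, let $G'\lhd G$ have finite index, and let $H_1,\dots,H_h$ be quasiconvex with $H_1$ infinite. Then $G$ is hyperbolic relative to a finite family of subgroups, each having a finite index subgroup conjugate into $H_1$, and there are Dehn fillings $G\to G_i$ along this family, with kernels in $G'$, that have the following properties. Let $H_{j,i}$ be the image of $H_j$ and let $\XX_i$ be the cusped space of $G_i$.
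\begin{enumerate}
\item[(a)] $G_i$ is hyperbolic and virtually special, each $H_{j,i}$ is quasiconvex, and $H_{1,i}$ has smaller height than $H_1$.
\item[(b)] Each $g\ne1$ has nontrivial image for large $i$, and each $g\notin H_j$ has image outside $H_{j,i}$ for large $i$.
\item[(c)] There are $\delta,\sigma$ independent of $i$ such that $\XX_i$ is $\delta$-hyperbolic and contains nonempty $H_{j,i}$-invariant $\sigma$-quasiconvex sets $Q_{j,i}$ with
\[
\dist(g,H_{j,i})\le2\dist(g,Q_{j,i})+\sigma\qquad(g\in G_i).
\]
\end{enumerate}
\end{thm}

The peripheral family is the one induced by the malnormal core of $H_1$, and the filling kernels are sufficiently deep subgroups of finite index. Uniform hyperbolicity and the statements about $H_1$ are in \cite{AGM09} and \cite[Appendix]{Ago}. Virtual specialness is the malnormal special quotient theorem \cite{Wis,AGM16}. The statements about the other $H_j$ are the results on wide fillings in \cite{GM}, which apply because the peripheral intersections of $H_j$ are separable. The set $Q_{j,i}$ is the image of the cusped space of $H_j$. Its points at depth $t$ lie within $t+O(1)$ of $H_{j,i}$, which gives the inequality in (c).

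\begin{thm}[Bartels \cite{Bar}]\label{thm:bartels}
Let $G$ be relatively hyperbolic with cusped space $\XX$, let $F\subset G$ be finite, and let $\eta>0$. There are a $G$-set $I$, whose stabilizers are virtually cyclic or conjugate into peripheral subgroups, and a continuous map $\nu:\partial\XX\to\Prob(I)$ such that $\|\nu(g^{-1}\xi)-\nu(\xi)g\|_1\le\eta$ for all $g\in F$ and $\xi\in\partial\XX$.
\end{thm}

This is the finite $\mathcal F$-amenability of the boundary action, stated with maps in place of open covers; see \cite[\S4]{GWY} for the equivalence.

\begin{proof}[Proof of Proposition \ref{prop:fill}]
Let $G$ be a virtually special hyperbolic quotient of $\Gamma$ in which representatives of the hyperplane stabilizers have quasiconvex images $H_1,\dots,H_h$. Put
\[
\beta(G)=\max\{r(H_1\backslash G),\dots,r(H_h\backslash G),r(G^\times)\}\ge r(G).
\]
Centralizers of nontrivial elements of $\Gamma$ are cyclic, so $\beta(\Gamma)=\rho$. Suppose that $H_1$ is infinite, and apply Theorem \ref{thm:filling} with $G'$ the image of $\Gamma_1$. We claim that
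\begin{equation}\label{eq:beta}
\limsup_{i\to\infty}\beta(G_i)\le\beta(G).
\end{equation}
Granting this, fill repeatedly until $H_1$ is finite, then do the same for $H_2$, and so on. The process stops because heights decrease. Allowing $\beta$ to grow by $2^{-t}\eps$ at the $t$-th filling proves the proposition.

Elements of infinite order in $G_i$ have virtually cyclic centralizers, so they contribute only $r(G_i)\le r(H_{1,i}\backslash G_i)$ to $\beta(G_i)$. It remains to bound $r(Y)$, where $Y$ is either $H_{j,i}\backslash G_i$ or the set of torsion elements of $G_i^\times$. We attach to each $y\in Y$ a set $Q_y\subseteq\XX_i$. For $y=H_{j,i}g$ let $Q_y=g^{-1}Q_{j,i}$. For a torsion element $y$ let $Q_y$ consist of the vertices moved at most $100\delta$ by every power of $y$, where we take $\delta\ge1$. These sets are nonempty and uniformly quasiconvex, and $Q_{yg}=g^{-1}Q_y$.

Let $B_L=\{y:\dist(1,Q_y)\le L\}$. By Theorem \ref{thm:filling}(b), any fixed ball about $1$ in $\XX$ maps isometrically onto the corresponding ball in $\XX_i$ for large $i$. Every point of $B_L$ is represented by an element of such a ball, whose radius depends only on $L$. For cosets this follows from (c), and for torsion elements from $\dist(1,y)\le2L+100\delta$. By (b), taking these representatives defines for large $i$ a locally equivariant map from $B_L$ to $H_j\backslash G$ or $G^\times$. Hence for each $L$
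\begin{equation}\label{eq:near}
r(B_L)\le\beta(G)\quad\text{for large }i.
\end{equation}

Now fix $\eta>0$. Take $\nu$ from Theorem \ref{thm:bartels} with $F$ the image of $S$, and extend it continuously to the compact space $\XX\cup\partial\XX$. For $y\notin B_L$ choose a shortest path from $1$ to $Q_y$, and let $p_y$ be its point at distance $L$ from $1$, regarded as a point of $\XX$. Nearest point projections to uniformly quasiconvex sets are uniformly coarsely Lipschitz, and geodesics with close endpoints fellow travel. So if $\gamma\in S$ and $y,y\gamma\notin B_L$, then for large $i$ the distance between $p_{y\gamma}$ and $\gamma^{-1}p_y$ is bounded independently of $L$ and $i$.

Points at bounded distance from each other have the same limits in $\partial\XX$. By compactness we can therefore fix $L$ so that $\|\nu(p_{y\gamma})-\nu(p_y)\gamma\|_1\le2\eta$. Lemma \ref{lem:radii}(a),(b) and the description of the stabilizers of $I$ give
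\[
r(Y\setminus B_L)\le r(I)+2\eta\le r(H_1\backslash G)+2\eta .
\]
For $n=\lceil2/\eta\rceil$ the set $B_L^{(n)}$ lies in some $B_{L'}$ with $L'$ independent of $i$. So \eqref{eq:near} and Lemma \ref{lem:radii}(c) give $r(Y)\le\beta(G)+3\eta$ for large $i$. This proves \eqref{eq:beta}.
\end{proof}

\section{The random action}\label{sec:model}

\subsection{The finite quotient}

Let $J=\lceil16s/\eps\rceil$. Choose $n_0\ge1$ and then $\kappa>0$ so that
\begin{equation}\label{eq:params}
\#\{\gamma:|\gamma|\le8J\}\,\rho^{n_0}\le(\rho+\eps)^{n_0},\qquad
e^{\kappa s}-1\le\frac{\eps}{16},\qquad e^{\kappa sn_0}\le2 .
\end{equation}
By virtual specialness and separability there is $\Gamma_1\lhd\Gamma$ of finite index such that $\Gamma_1\backslash\CC$ is special, and the hyperplanes crossed by any geodesic of length at most $sn_0$ lie in distinct $\Gamma_1$-orbits. Let $G=\Gamma/N$ be given by Proposition \ref{prop:fill}. It is infinite, because $r(G)<1$ for one of our measures.

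Reducing a faithful integral representation of $G$ modulo large primes gives normal subgroups $\Gamma_0\lhd\Gamma$, with $N\le\Gamma_0\le\Gamma_1$ and of index $k\to\infty$, such that
\begin{equation}\label{eq:inj}
N\backslash\CC\to\CC_0=\Gamma_0\backslash\CC\quad\text{is injective on balls of radius }c\log k .
\end{equation}
\emph{From now on $k$ is sufficiently large. The constants $c>0$, and those implied by $O(\cdot)$, may depend on everything chosen before $\Gamma_0$, but not on $k$.}

Let $Y=\Gamma_0\backslash\Gamma$, viewed as a set of $k$ vertices of $\CC_0$. Let $\W$ be the set of hyperplanes of $\CC_0$, so that $|\W|=O(k)$. For $w\in\W$ let $\st(w)$ consist of $w$ and the hyperplanes that cross it. The hyperplanes of $N\backslash\CC$ are compact. Hence there are constants $D$ and $R$ such that $|\st(w)|<D$, and the union of the edges dual to $w$ has diameter at most $R$, for all $w$. We record four properties.

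\begin{enumerate}
\item[(P1)] A subset of $Y$ of diameter $O(\log\log k)$ has $r\le\rho+\eps$. So does a set of pairs $(y_1,y_2)\in Y^2$ with $0<\dist(y_1,y_2)=O(1)$.
\item[(P2)] A geodesic of $\CC$ of length at most $sn_0$ crosses distinct elements of $\W$.
\item[(P3)] If a geodesic of $\CC$ crosses $w\in\W$ twice, then in between it crosses an element of $\W\setminus\st(w)$.
\item[(P4)] A path in $N\backslash\CC$ whose endpoints are more than $DR$ apart crosses at least $D$ distinct elements of $\W$.
\end{enumerate}

For (P1), use \eqref{eq:inj} to lift the set locally equivariantly to $G$, or to $G^\times$ by way of $(y_1,y_2)\mapsto y_1^{-1}y_2$. Property (P2) holds by the choice of $\Gamma_1$.

For (P3), consider two successive crossings of $w$ and suppose that every hyperplane met in between crosses $w$. Since $\CC_0$ has no inter-osculation, the first edge dual to $w$ can be slid across squares along the geodesic until it meets the second. By (P2) the two edges then coincide. So the geodesic crosses a hyperplane of $\CC$ twice, which is impossible.

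For (P4), a path in $\CC_0$ that crosses fewer than $D$ hyperplanes has diameter at most $DR$, and by \eqref{eq:inj} so do its lifts to $N\backslash\CC$.

\subsection{Labels and configurations}

Let $\F$ be a field of characteristic two with $|\W|<|\F|\le2|\W|$, and let $\K$ be its extension of degree $k^{15}$. Put $m=|\K|$. Choose Vandermonde vectors $a_w\in\F^D$, $w\in\W$, so that any $D$ of them are linearly independent. Choose linear forms $b_w$ on $\F^D$ with
\begin{equation}\label{eq:orth}
b_w(a_u)=0\iff u\in\st(w).
\end{equation}
This is possible because each $u\notin\st(w)$ rules out a proper subspace of the annihilator of $\{a_{u'}:u'\in\st(w)\}$, and fewer than $|\F|$ proper subspaces cannot cover a vector space. We extend $b_w$ to $\K^D$.

The set of \emph{labels} is $\EE=\W\times\K$. Let $f:\EE\to\K$ be a uniformly random function. By \eqref{eq:orth}, the maps
\[
\zeta\longmapsto\zeta+f(w,b_w\zeta)\,a_w
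\]
are involutions of $\K^D$, and those attached to crossing hyperplanes commute. Using the map attached to $w$ to lift the edges dual to $w$ therefore defines a covering $\widehat\CC\to\CC_0$ with fiber $\K^D$. We give the lifted edge at $\zeta$ the label $(w,b_w\zeta)$. This label is the same from both ends, and opposite edges of a square have the same label.

For a vertex $z$ of $\widehat\CC$, let $\dist(z,e)$ be the distance from $z$ to the nearest edge with label $e$. It does not depend on $f(e)$, since a shortest path to such an edge uses none.

Path lifting makes $\widehat Y=Y\times\K^D$ a $\Gamma$-set, whose elements we call \emph{particles}. Let $X$ be the set of subsets of $\widehat Y$ that contain exactly one particle over each point of $Y$. This is our random $\Gamma$-set. Its underlying set $(\K^D)^Y$ does not depend on $f$, and $|X|=m^{Dk}$. The next two sections prove the following.

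\begin{thm}\label{thm:prob}
$\PP\big[\|\pi_X^0(\alpha)\|^2\ge\rho+11\eps\big]\to0$ as $k\to\infty$.
\end{thm}

\section{Delocalization}\label{sec:deloc}

For $e\in\EE$, let $Z_e\subseteq X$ be the set of configurations having a particle within distance $s$ of $e$. For $\gamma\in\Gamma$, the particles of $x\in X$ make $k|\gamma|$ edge crossings in all as they follow the geodesic of $\gamma$. Let $Z_\gamma$ be the set of $x$ for which two of these crossings have the same label.

\begin{prop}\label{prop:deloc}
With probability at least $1-m^{-3}$,
\[
\|\pi_X(\mu)^{k^6}1_Z\|\le2k\,(\rho+8\eps)^{k^6}
\]
for every $Z=Z_e$ and for every $Z=Z_\gamma$ with $|\gamma|\le sk^4$.
\end{prop}

\subsection{Short relations are few}

For $\xi\in\F^\EE$ write $|\xi|$ for the size of its support, and put $\xi\cdot f=\sum_e\xi(e)f(e)$. Let $L=k^7$. The next lemma plays the role that tangle-freeness has for random graphs.

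\begin{lem}\label{lem:relations}
With probability at least $1-m^{-3}$ the following holds for all $z_1,z_2\in\widehat Y$. There are at most $k^{O(1)}$ vectors $\xi\in\F^\EE$ with $|\xi|\le4L$ and $\xi\cdot f=0$ that are supported on labels within distance $L$ of $z_1$ or $z_2$.
\end{lem}

\begin{proof}
Explore the two balls, revealing $f$ at each label when it is first met. This produces at most $e^{O(L)}$ independent uniform elements of $\K$, and we pad the list to a fixed length. There are $e^{O(L^2)}\le m^{1/2}$ linear forms over $\F$ in this list with at most $4L$ terms. Any $t$ linearly independent forms vanish simultaneously with probability $m^{-t}$. So the vanishing forms span a space of dimension at least $t$ with probability at most $m^{-t/2}$. Take $t=4D+8$, sum over the $k^2m^{2D}$ pairs, and note that $|\F|^t=k^{O(1)}$.
\end{proof}

For the rest of this section we fix $f$ satisfying the conclusion of Lemma \ref{lem:relations}.

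\subsection{Particles that leave a trail}

Put
\[
\theta(t)=\max_{e\in\EE}\,r\big(\{z\in\widehat Y:\dist(z,e)\le t\}\big).
\]
The set in question projects to a subset of $Y$ of diameter at most $2t+R$. By (P1),
\begin{equation}\label{eq:base}
\theta(t)\le\rho+\eps\qquad\text{if }t=O(\log\log k).
\end{equation}
We shall reduce larger values of $t$ to this range by taking logarithms twice.

Fix $w\in\W$ and $j\in\{1,2\}$. Consider tuples $(z_1,\dots,z_j,\xi)$, where the particles $z_i=(y_i,\zeta_i)$ lie over distinct points of $Y$ and $\xi\in\F^\EE$. Let $\gamma$ act by moving the particles, and by adding $b_w(a_u)$ to $\xi(e)$ whenever a particle crosses an edge with a label $e=(u,\cdot)$. This is an action of $\Gamma$, since the characteristic is two and opposite edges of a square have equal labels. It preserves
\begin{equation}\label{eq:invariant}
b_w\zeta_1+\dots+b_w\zeta_j+\xi\cdot f\in\K .
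\end{equation}
Let $\mathcal T(t)$ be the set of tuples with $|\xi|\le t$.

\begin{lem}\label{lem:trail}
For $t\ge4$ we have $r(\mathcal T(t))\le\max\{\theta(\kappa^{-1}\log t),\,\rho+3\eps\}+\eps$.
\end{lem}

\begin{proof}
To a tuple in $\mathcal T(t)$ attach the following weights on $\EE\sqcup\{*\}$:
\[
\omega(e)=1_{\xi(e)\ne0}\Big(\exp(-\kappa\dist(z_1,e))-\frac1t\Big)_+,\qquad
W=\sum_{e\in\EE}\omega(e),\qquad\omega(*)=(J-W)_+ .
\]
Their total mass is $\max\{J,W\}$. A step in $S$ changes distances by at most $s$, and changes $\xi$ at no more than $2s$ labels. If the step stays in $\mathcal T(t)$, it therefore changes $\omega$ in $\ell^1$ by at most $2[(e^{\kappa s}-1)(W+1)+2s]$. By \eqref{eq:params} and the choice of $J$, the normalized weights change by at most $\eps$.

Apply Lemma \ref{lem:radii}(b) with the trivial action on $\EE\sqcup\{*\}$. Where $\omega(e)>0$ we have $\dist(z_1,e)\le\kappa^{-1}\log t$, so this set has $r\le\theta(\kappa^{-1}\log t)$. It remains to show that $A=\mathcal T(t)\cap\{W<J\}$ has $r(A)\le\rho+3\eps$.

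Let $B_1$ be the set of tuples for which $y_1$ is within $sn_0$ of an edge dual to an element of $\st(w)$. If $j=2$, let $B_2$ be the set for which $\dist(y_1,y_2)\le2sn_0+R$; otherwise let $B_2=\emptyset$. By (P1), $r(B_i^{(n)})\le\rho+\eps$ for $n=\lceil2/\eps\rceil$. After two applications of Lemma \ref{lem:radii}(c), it suffices to prove that $r(A\setminus(B_1\cup B_2))\le\rho+\eps$.

Take a tuple in this set, and suppose that $\gamma\in S^{n_0}$ moves it into $A$. By (P2), the first particle crosses $|\gamma|$ distinct hyperplanes. None of them is in $\st(w)$, and none is crossed by the second particle. So by \eqref{eq:orth}, $\xi$ changes at each of the corresponding $|\gamma|$ labels, and each such label lies in the support of $\xi$ either before or after the move. It is within $sn_0$ of both positions of the first particle, so it has weight at least $\frac12-\frac1t\ge\frac14$ at that moment. As $W<J$ at both moments, $|\gamma|\le8J$. The $n_0$-step walk produces such a $\gamma$ with probability at most $(\rho+\eps)^{n_0}$ by \eqref{eq:params}. Lemma \ref{lem:radii}(e) completes the proof.
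\end{proof}

\subsection{Proof of Proposition \ref{prop:deloc}}

Let $n=\lceil\log^2k\rceil$, so that $(k^{O(1)})^{1/n}\to1$, and let $t\le L/2$.

\emph{One label.} Let $e=(w,\beta)$. Let $A'(t)$ be the set of pairs $(z,\xi)\in\mathcal T(t)$ such that $\xi$ is supported within distance $t$ of $z$ and the invariant \eqref{eq:invariant} equals $\beta$. If $\dist(z,e)\le t$, then the trail left along a shortest path from $z$ to $e$ gives such a pair. We have $A'(t)^{(n)}\subseteq A'(t+sn)$. Two elements of the latter set with the same $z$ differ by one of the vectors counted in Lemma \ref{lem:relations}. Thus Lemmas \ref{lem:radii}(d) and \ref{lem:trail} give
\[
\theta(t)\le\max\{\theta(\kappa^{-1}\log(t+sn)),\,\rho+3\eps\}+2\eps .
\]
With \eqref{eq:base}, this yields $\theta(t)\le\rho+5\eps$ for $t=O(\log k)$, and then
\begin{equation}\label{eq:one}
\theta(t)\le\rho+7\eps\qquad(t\le L/2).
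\end{equation}

\emph{Two particles.} Let $\mathcal P(t)$ be the set of pairs of particles over distinct points of $Y$ that are both within distance $t$ of one label. Adding the two trails lifts such a pair, for some $w$, to an element of $\mathcal T(2t)$ on which \eqref{eq:invariant} vanishes. There are $O(k)$ choices of $w$, so the same argument gives
\begin{equation}\label{eq:two}
r(\mathcal P(t))\le\max\{\theta(O(\log k)),\,\rho+3\eps\}+2\eps\le\rho+7\eps\qquad(t\le L/2).
\end{equation}

\emph{One particle and a relation.} Let $\mathcal R(t)$ be the set of particles $z$ for which there is a nonzero $\xi$ with $|\xi|\le t$ and $\xi\cdot f=0$, supported within distance $t$ of $z$. Lift $z$ to the pairs $(z,e)\in\widehat Y\times\EE$ with $e$ in the support of such a $\xi$, where $\Gamma$ acts trivially on $\EE$. On the $n$-step neighborhood of this lift, the projection to $\widehat Y$ is at most $k^{O(1)}$-to-one by Lemma \ref{lem:relations}. Hence
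\begin{equation}\label{eq:self}
r(\mathcal R(t))\le\theta(t+sn)+\eps\le\rho+8\eps\qquad(t\le L/4).
\end{equation}

Suppose that a particle repeats a label while following the geodesic of $\gamma$. At the first repetition, two crossings $i<i'$ have the same label $(w,\cdot)$, and the labels $e_l=(w_l,\cdot)$ met in between are distinct. Then
\[
\sum_{i<l<i'}b_w(a_{w_l})f(e_l)=0,
\]
and some coefficient is nonzero by (P3) and \eqref{eq:orth}. So the particle lies in $\mathcal R(|\gamma|)$. Consequently every $x\in Z_\gamma$ contains a particle in $\mathcal R(|\gamma|)$ or a pair in $\mathcal P(|\gamma|)$.

Finally apply Lemma \ref{lem:radii}(d), with $k^6$ steps, to the set of configurations with one or two marked particles. Its projection to $X$ is at most $k^2$-to-one. Taking a $k^6$-step neighborhood increases $t$ by at most $sk^6$, so $t$ stays below $L/4$. Forgetting the unmarked particles is equivariant. The proposition now follows from Lemma \ref{lem:radii}(a) and \eqref{eq:one}--\eqref{eq:self}. \qed

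\section{The influence method}\label{sec:infl}

\subsection{Runs with fresh values}

Fix $\gamma$ with $|\gamma|\le sk^4$. List the $q=k|\gamma|=O(k^5)$ crossings that it causes, one particle after another, and let $w_i\in\W$ be the hyperplane of the $i$-th crossing. Given $x\in X$ and $\bt\in\K^q$, perform the crossings as follows. At step $i$, if the moving particle carries the vector $\zeta$, record the label $e_i(x,\bt)=(w_i,b_{w_i}\zeta)$ and add $t_ia_{w_i}$ to $\zeta$. Let $x_\bt\in X$ be the final configuration. None of this depends on $f$, and the second coordinate of $e_i(x,\bt)$ is an affine function of $t_1,\dots,t_{i-1}$.

For $K\subseteq\{1,\dots,q\}$, the \emph{$K$-run} from $x$ takes $t_i=f(e_i)$ for $i\in K$, and takes $t_i$ independent and uniform for $i\notin K$. The \emph{true run}, in which $K$ is everything, ends at $x\gamma$. Let $p_K(x,f)$ be the probability, given $f$, that the $K$-run records some label twice.

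\begin{lem}\label{lem:runs}
With probability at least $1-m^{-3}$ we have $p_K(x,f)\le m^{-1/2}$ for all $\gamma$ with $|\gamma|\le sk^4$, all $K$, and all $x\notin Z_\gamma$.
\end{lem}

\begin{proof}
Fix $\gamma,K,x$ and let $h=3Dk+12$. Perform the true run and then $h$ conditionally independent $K$-runs, revealing $f$ only where it is read. Suppose that the true run repeats no label, and let $t_i^0$ be its values. We bound the probability that a given $K$-run repeats a label, conditionally on the earlier runs.

Call $i$ \emph{fixed} if $i\in K$ and the affine function $e_i(x,\bt)$ involves only variables with fixed indices. Call $i$ \emph{free} otherwise. This is a recursive definition. In the \emph{ideal run}, $t_i=t_i^0$ for fixed $i$, and the free $t_i$ are independent and uniform.

In the ideal run, a label that involves a free variable equals any given label with probability at most $1/m$. For two labels with the same hyperplane, the difference either involves a free variable and is uniform, or has the nonzero value that it has in the true run. So, outside an event of probability $(h+2)q^2/m$, the labels of the ideal run are distinct, and those that involve a free variable were not read in earlier runs. Until this fails, each free step of the $K$-run receives a fresh uniform value and each fixed step receives $t_i^0$. The two runs can therefore be coupled to agree outside that event. It follows that
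\[
\E\big[1_{x\notin Z_\gamma}\,p_K(x,f)^h\big]\le\big(k^{O(1)}/m\big)^h .
\]
By Markov's inequality the assertion fails for $\gamma,K,x$ with probability at most $m^{-h/3}$. There are at most $e^{O(k^5)}m^{Dk}\le m^{Dk+1}$ such triples.
\end{proof}

We call $f$ \emph{good} if the conclusions of Proposition \ref{prop:deloc} and Lemma \ref{lem:runs} hold.

\subsection{Outliers have small influence}

Put $\rho_i=\rho+(8+i)\eps$. Let $T=T_f$ be the operator on $\ell^2(X)$ that equals $\pi_X(\alpha^*\alpha)$ on functions of mean zero and vanishes on constants. Then $0\le T\le1$ and $\|T\|=\|\pi_X^0(\alpha)\|^2$. Let $\Pi_i$ be the spectral projection of $T$ for $(\rho_i,\infty)$. Since $\mu$ dominates $\alpha^*\alpha$, Proposition \ref{prop:deloc} gives, for good $f$ and the sets $Z$ considered there,
\begin{equation}\label{eq:deloc}
\|\Pi_11_Z\|\le\rho_1^{-k^6}\|\pi_X(\mu)^{k^6}1_Z\|\le e^{-ck^6}.
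\end{equation}

Let $p=k^{17}$ and define
\[
v=v_f=\frac{T^p}{(\Tr T^{2p}+\rho_3^{2p})^{1/2}} .
\]
We regard $v$ as a vector in the Hilbert space of $X\times X$ matrices with the Hilbert--Schmidt norm $\|\cdot\|_2$, on which operators act from the left. Its columns have mean zero, and $\|v\|_2\le1$. If $\|T\|\ge\rho_3$, then $\|v\|_2^2\ge\frac12$. Since $\log|X|=O(k^{16}\log k)$,
\begin{equation}\label{eq:bulk}
\|(1-\Pi_2)v\|_2^2\le|X|(\rho_2/\rho_3)^{2p}\le m^{-2}.
\end{equation}

Write $v=\sum_{U\subseteq\EE}v_U$ for the Hoeffding decomposition of $v$ as a function of $f$ \cite[Ch.~8]{OD}. The terms are orthogonal, and $v_U$ depends only on $f|_U$. If $f^e$ is obtained from $f$ by resampling $f(e)$, then
\begin{equation}\label{eq:ES}
\sum_U|U|\,\E\|v_U\|_2^2=\frac12\sum_{e\in\EE}\E\|v_f-v_{f^e}\|_2^2 .
\end{equation}

\begin{lem}\label{lem:influence}
$\sum_U|U|\,\E\|v_U\|_2^2=O(k)$.
\end{lem}

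\begin{proof}
Suppose that $f$ and $f'=f^e$ are both good, and use primes for objects attached to $f'$. The set $Z=Z_e$ is the same for $f$ and $f'$, and elements of $S$ act in the same way on configurations outside $Z$. So the self-adjoint operator $V=T-T'$ satisfies $V=1_ZV1_Z$ and $\|V\|\le1$.

Let $(\lambda_i,\psi_i)$ and $(\lambda_j',\psi_j')$ be orthonormal eigensystems of $T$ and $T'$. Then
\[
\|T^p-T'^p\|_2^2=\sum_{i,j}(\lambda_i^p-\lambda_j'^p)^2|\langle\psi_i,\psi_j'\rangle|^2,\qquad
(\lambda_i-\lambda_j')\langle\psi_i,\psi_j'\rangle=\langle V\psi_i,\psi_j'\rangle .
\]
Consider the terms with $\lambda_i>\lambda_j'$. Those with $\lambda_i\le\rho_2$ sum to at most $|X|\rho_2^{2p}\le m^{-2}\rho_3^{2p}$. Now fix $i$ with $\lambda_i>\rho_2$. The terms with $\lambda_j'\le\rho_1$ sum to at most $\eps^{-2}\lambda_i^{2p}\|V\psi_i\|^2$. By \eqref{eq:deloc}, the terms with $\lambda_j'>\rho_1$ sum to at most
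\[
p^2\lambda_i^{2p-2}\|\Pi_1'1_Z\|^2\|V\psi_i\|^2\le\lambda_i^{2p}\|V\psi_i\|^2 .
\]
Moreover $\sum_i\lambda_i^{2p}\|V\psi_i\|^2\le\|1_ZT^p\|_2^2$. The terms with $\lambda_i<\lambda'_j$ are treated symmetrically.

Nonzero vectors satisfy $\big\|\frac a{\|a\|}-\frac b{\|b\|}\big\|\le\frac{2\|a-b\|}{\max\{\|a\|,\|b\|\}}$. Applying this to $(T^p,\rho_3^p)$ and $(T'^p,\rho_3^p)$ gives
\[
\|v-v'\|_2^2=O\big(\|1_{Z_e}v\|_2^2+\|1_{Z_e}v'\|_2^2+m^{-2}\big).
\]
The pair $(f,f')$ is exchangeable, and both are good except with probability $O(m^{-3})$. Therefore $\E\|v-v'\|_2^2=O(\E\|1_{Z_e}v\|_2^2+m^{-2})$. Each configuration lies in $O(k)$ of the sets $Z_e$, and $|\EE|=O(km)$. Summing over $e$ and using \eqref{eq:ES} finishes the proof.
\end{proof}

\subsection{Functions of low degree decorrelate}

Let $\tau=e^{-k^2}$ and $j=\lceil k^{7/2}\rceil$, and put
\[
u=\sum_U\tau^{|U|}v_U .
\]
Equivalently $u_f=\E[v_{f'}\mid f]$, where each value of $f'$ is copied from $f$ with probability $\tau$ and resampled otherwise. The columns of $u$ have mean zero, and $\|u\|_2\le1$.

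\begin{lem}\label{lem:decay}
Suppose that $|\gamma|\le sk^4$ and that the image of $\gamma$ in $G$ has length greater than $(2j+1)(DR+1)$. Then $|\E\langle\pi_X(\gamma)u,u\rangle|\le e^{-k^5}$.
\end{lem}

\begin{proof}
Identify $\ell^2(X)$ with $\ell^2(\K^D)^{\otimes k}$. Then $\pi_X(\gamma)=g_1\cdots g_q\Sigma$, where $g_i$ is the involution for the $i$-th crossing, acting on one tensor factor, and $\Sigma$ is a fixed permutation of the factors. The mean $P_i=\E g_i$ averages that factor over translations by $\K a_{w_i}$. Expand
\[
\pi_X(\gamma)=\sum_{K\subseteq\{1,\dots,q\}}B_K,
\]
where $B_K$ has $g_i-P_i$ in position $i$ if $i\in K$, and $P_i$ if $i\notin K$.

\emph{Small $K$.} Suppose that $|K|\le2j$. The path of each particle then has a subpath with no step in $K$ whose endpoints in $N\backslash\CC$ are more than $DR$ apart. By (P4) the vectors $a_{w_i}$ along this subpath span $\K^D$. So the product of the corresponding $P_i$ is the projection onto the constants in that particle's factor. This projection is fixed by every $P_i$, and annihilated on both sides by every $g_i-P_i$, acting on that factor. Hence $B_K=0$ unless $K=\emptyset$, and $B_\emptyset$ is the projection onto the constants of $\ell^2(X)$. In all cases $B_Ku=0$.

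\emph{Large $K$.} Suppose that $|K|>2j$. We have
\[
B_K\psi(x)=\sum_{\bt\in\K^q}m^{|K|-q}\prod_{i\in K}\Big(1_{f(e_i(x,\bt))=t_i}-\frac1m\Big)\,\psi(x_\bt).
\]
Write $B_K=B_K'+B_K''$, where $B_K'$ keeps the pairs $(x,\bt)$ for which $e_1,\dots,e_q$ are distinct. Replacing each minus sign above by a plus sign gives the sum, over $K'\subseteq K$, of the transition matrices of the $K'$-runs. These matrices are doubly stochastic, so $\|B_K'\|\le2^q$.

If $|U|,|U'|\le j$, then $\E\langle B_K'v_U,v_{U'}\rangle=0$. Indeed, for each $(x,\bt)$ that is kept, some label $e_i$ with $i\in K$ lies outside $U\cup U'$, and its centered factor is independent of everything else in that term. The part of $u$ with $|U|>j$ has norm at most $\tau^j$ in mean square. Consequently
\begin{equation}\label{eq:distinct}
|\E\langle B_K'u,u\rangle|\le2^{q+1}\tau^j .
\end{equation}

Let $|u(x)|$ denote the norm of row $x$ of $u$. Cauchy--Schwarz and double stochasticity give
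\[
|\E\langle B_K''u,u\rangle|\le\sum_{K'\subseteq K}\Big(\E\sum_x|u_f(x)|^2\,p_{K'}(x,f)\Big)^{1/2}.
\]
Use $|u_f(x)|^2\le\E[|v_{f'}(x)|^2\mid f]$, and then condition on $f'$. Until its first repeated label, the $K'$-run reads only new values of $f$. Each of these is independently copied from $f'$ with probability $\tau$, and is uniform otherwise. So $\E[p_{K'}(x,f)\mid f']$ is an average of the numbers $p_{K''}(x,f')$ with $K''\subseteq K'$. For good $f'$, Lemma \ref{lem:runs} together with \eqref{eq:deloc} and \eqref{eq:bulk} gives
\[
\sum_x|v_{f'}(x)|^2\,p_{K''}(x,f')\le\|1_{Z_\gamma}v_{f'}\|_2^2+m^{-1/2}\le e^{-ck^6},
\]
where $Z_\gamma$ is defined using $f'$. The other $f'$ contribute $O(m^{-3})$. Thus $|\E\langle B_K''u,u\rangle|\le2^qe^{-ck^6}$.

Adding \eqref{eq:distinct} and summing over $K$ gives the bound $4^q(2\tau^j+e^{-ck^6})$. This is at most $e^{-k^5}$, since $q=O(k^5)$ and $\tau^j\le e^{-k^{11/2}}$.
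\end{proof}

\subsection{Proof of Theorem \ref{thm:prob}}

Suppose that $\PP[\|T\|\ge\rho_3]\ge\eta$ for a fixed $\eta>0$ and arbitrarily large $k$. We allow constants to depend on $\eta$. Then $\E\|v\|_2^2\ge\eta/2$. By Lemma \ref{lem:influence}, the terms with $|U|=O(k)$ carry at least $\eta/4$ of this mass, and so
\[
\E\langle u,v\rangle=\sum_U\tau^{|U|}\,\E\|v_U\|_2^2\ge e^{-O(k^3)} .
\]
By \eqref{eq:bulk} and Cauchy--Schwarz, $\E\|\Pi_2u\|_2^2\ge e^{-O(k^3)}$. With $n=k^4$, positivity of $T$ gives
\[
\E\langle T^nu,u\rangle\ge e^{-O(k^3)}(\rho+10\eps)^n .
\]
On the other hand $T^nu=\pi_X((\alpha^*\alpha)^n)u$, and $\mu^n$ dominates $(\alpha^*\alpha)^n$. There are $e^{O(j)}$ elements of $G$ too short for Lemma \ref{lem:decay} to apply, and each has $\mu^n$-measure at most $r(G)^n$. Hence
\[
\E\langle T^nu,u\rangle\le e^{O(k^{7/2})}(\rho+\eps)^n+e^{-k^5}.
\]
The two estimates are incompatible for large $k$. \qed

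\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove a lower bound that holds for every $f$. Let $H$ be the stabilizer of a hyperplane $\widetilde w$ of $\CC$, chosen so that $r(H\backslash\Gamma)=\rho$. For $x\in X$, the particle of $x$ over the base point of $Y$ determines a lift $\CC\to\widehat\CC$. Under this lift all edges dual to $\widetilde w$ receive one and the same label. As a function of $x$, that label is invariant under $H\cap N$ and takes $m$ values equally often. Testing $\pi_X(\mu^n)$ on the indicator of a level set gives
\[
\|\pi_X^0(\mu)\|^n\ge\mu^n(H\cap N)-\frac1m\qquad(n\ge1).
\]
As $H\cap N$ has finite index in $H$, we have $\mu^n(H\cap N)^{1/n}\to\rho$. Since $N$ does not depend on $k$, it follows that $\|\pi_X^0(\mu)\|\ge\rho-\eps$ for large $k$.

Combining this with Theorem \ref{thm:prob}, for any finite family of elements $\alpha$ and any small $\eps$ we obtain arbitrarily large finite $\Gamma$-sets $X$ such that
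\[
\|\pi_X^0(\alpha)\|^2\le\|\lambda_\HH(\alpha^+)\|^2+11\eps,\qquad
\|\pi_X^0(\alpha^+)\|^2\ge\|\lambda_\HH(\alpha^+)\|^2-\eps
\]
for every $\alpha$ in the family. Such an $X$ is transitive, because the family contains a probability measure for which the first bound is less than one. Now let $\eps\to0$, and let the family exhaust a countable dense subset of the unit sphere of $\C[\Gamma]$ in the $\ell^1$ norm. The theorem follows by continuity and homogeneity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riem}]
Let $\lambda_*=\min_H\lambda_0(H\backslash\widetilde M)$. Let $h_t$ be the heat kernel of $\widetilde M$, let $F$ be a bounded fundamental domain, and fix $t\ge1$. The space of new functions on $M_n$ is $L^2(F)\otimes\ell^2_0(X_n)$. On it $e^{-t\Delta}$ has the operator-valued kernel $\pi^0_{X_n}(\alpha_{y,z})$, where
\[
\alpha_{y,z}=\sum_\gamma h_t(y,\gamma z)\,\gamma\qquad(y,z\in F).
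\]
By the Gaussian upper bound for $h_t$, these elements form a relatively compact subset of $\ell^1(\Gamma)$. So the upper bound of Theorem \ref{thm:main} holds for them uniformly, and
\[
\limsup_{n\to\infty}e^{-t\lambda_1^{\rm new}(M_n)}\le\mathrm{vol}(M)\sup_{y,z\in F}\|\lambda_\HH(\alpha_{y,z})\| .
\]
The parabolic Harnack inequality \cite{LY}, applied in each variable, gives
\[
h_t(y,\gamma z)\le C\int_F\int_Fh_{t+2}(y',\gamma z')\,dy'dz'
\]
with $C$ independent of $t\ge1$ and $\gamma$. Up to a constant, the right-hand side is the coefficient of $\gamma$ in the compression of $e^{-(t+2)\Delta}$ to the functions on $H\backslash\widetilde M$ that are constant on translates of $F$. By positivity, $\|\lambda_\HH(\alpha_{y,z})\|\le C'e^{-t\lambda_*}$. Take logarithms, divide by $t$, and let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
By \cite{BHW} in the arithmetic case and \cite{NR} in the reflection case, $\pi_1(M)$ acts properly and cocompactly on the cube complex dual to a family of totally geodesic hyperplanes of $\mathbb H^d$ with cocompact stabilizers. These stabilizers have critical exponent $\delta=d-2\ge(d-1)/2$. By the Elstrodt--Patterson--Sullivan formula \cite{Sul},
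\[
\lambda_0(H\backslash\mathbb H^d)=\delta(d-1-\delta)=d-2 .
\]
Apply Theorem \ref{thm:riem}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
The following statements hold with probability tending to one. The group $\Gamma$ is non-elementary, torsion-free and hyperbolic, and it acts properly and cocompactly on the cube complex dual to the hypergraphs of its Cayley complex. The hypergraphs are trees of valence at most $b\ell$, and two vertices at distance $i$ in such a tree are at distance at least $i\ell/4$ in the Cayley graph \cite{OW}. Moreover, the spectral radius $\varrho$ of the simple random walk $\nu$ on $\Gamma$ is $\sqrt{2a-1}/a+o(1)$ \cite{Oll}.

A hyperplane stabilizer $H$ therefore has at most $C(b\ell)^{4n/\ell}$ elements of word length at most $n$, with $C$ independent of $n$. This gives $\nu^n(H)\le C(b\ell)^{4n/\ell}\varrho^n$, and hence
\[
\|\lambda_\HH(\nu)\|\le(b\ell)^{4/\ell}\varrho=\frac{\sqrt{2a-1}}{a}+o(1).
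\]
In particular every hyperplane has infinite orbit. Apply Theorem \ref{thm:main} to the adjacency element $2a\nu$.
\end{proof}

\end{document}
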